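\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist{nosep}
\setlist[enumerate]{label=(\roman*)}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cZ}{\mathcal Z}

\title{Better-Than-2-Approximations for Hypergraph, Element\\ and Multi-Unit Connectivity Augmentation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Approximation factors below $2$ are known for raising the edge-connectivity of a graph by one unit with links from a given set. The algorithms behind them depend on the cactus of minimum cuts, which no longer describes the problem when the connectivity has to go up by more than one.

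We beat the factor $2$ for covering an arbitrary symmetric crossing supermodular function, provided that its values are bounded above by a constant and the link costs have bounded ratio. The algorithm is deterministic. It applies to raising the edge-connectivity of a hypergraph or a graph by any fixed amount. It also applies to raising the edge- or element-connectivity of a terminal set by any fixed amount, using links between terminals. The method looks for a large matching of links that a directed solution can use in both directions. Supermodularity and symmetry replace the cactus throughout.
\end{abstract}

\section{Introduction}

In the Connectivity Augmentation Problem (CAP), we receive a graph and a set of links, and we want to buy few links so that the edge-connectivity goes up by one. The same question can be asked for an increase by $d\ge 2$ units, for a hypergraph in place of a graph, and for the edge- or element-connectivity of a set of terminals. With links between terminals, each of these problems asks to cover a symmetric crossing supermodular function by links. If any two vertices may be joined any number of times at unit cost, there is an exact min-max theorem~\cite{BF}. With a prescribed link set, the problem contains the Tree Augmentation Problem (TAP) and is APX-hard~\cite{KKL}. A $2$-approximation follows by directing the links~\cite{Frank,KV} or by iterative rounding~\cite{Jain}.

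For an increase by one unit, much better factors are known. Byrka, Grandoni and Jabal Ameli~\cite{BGJ} first beat $2$ for CAP, and Nutov~\cite{Nutov} extended this to symmetric crossing families. Cecchetto, Traub and Zenklusen obtained $1.393$ for CAP~\cite{CTZ21} and $1.29$ for its leaf-to-leaf case~\cite{CTZ22}. A recent preprint~\cite{Kortsarz} claims $4/3$ for TAP. With link costs, Adjiashvili~\cite{Adj} beat $2$ for TAP with bounded costs. For arbitrary costs, the factors are now $1.5+\varepsilon$ for CAP~\cite{TZ} and $1.49$ for TAP~\cite{CDKS}.

Far less is known for larger increases. The closest results concern graphs and the target connectivity $2$. Grandoni, Jabal Ameli and Traub~\cite{GJT} beat $2$ for Forest Augmentation, where all links cost $1$. Hommelsheim and Kollenberg~\cite{HK} did so for the case where there are no free edges and the costs have bounded ratio. For larger targets, one can match the optimal cost by giving up a few units of connectivity~\cite{HKZ}. We are not aware of a published factor below $2$ for raising the connectivity of a general graph or hypergraph by two units, even with unit costs.

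The goal of this paper is to beat $2$ for all of these problems by a single argument. Our starting point is the matching-based method of~\cite{CTZ22}, which selects a matching of links and completes it with an integral directed LP. We show how to carry out this plan with no cactus and without assuming that links join leaves.

\subsection{Preliminaries}

Let $p$ be an integer function on the nonempty proper subsets of a finite set $V$. It is \emph{symmetric} if $p(X)=p(V\setminus X)$. It is \emph{crossing supermodular} if
\[
p(X)+p(Y)\le p(X\cap Y)+p(X\cup Y)\qquad\text{whenever } X\cap Y\ne\emptyset \text{ and } X\cup Y\neq V .
\]
An instance of the \emph{Supermodular Augmentation Problem} (SAP) consists of such a function, given by a value oracle, and a set $L$ of links on $V$ with costs $c$. Parallel links are allowed, and each link can be bought once. The task is to find a cheapest $J\subseteq L$ with $|J\cap\delta(X)|\ge p(X)$ for all $X$. The instance is \emph{$(d,M)$-bounded} if $p\le d$ and $1\le c\le M$. We assume feasibility, fix an optimal solution $\OPT$, and write $\opt=c(\OPT)$. The \emph{cut LP} is the relaxation with variables $x\in[0,1]^L$ and constraints $x(\delta(X))\ge p(X)$.

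Fix a root $r\in V$. A \emph{cut} is a nonempty subset of $V\setminus\{r\}$. Replace each link by two antiparallel \emph{arcs}, each with the cost of the link. For $U\subseteq L$, let $\vec U$ be the set of its arcs, and put $O=\overrightarrow{\OPT}$. Let $\delta^-(X)$ be the set of arcs entering $X$. The polytope
\[
P=\{z\in[0,1]^{\vec L}: z(\delta^-(X))\ge p(X)\text{ for every cut }X\}
\]
is integral~\cite{Frank}. One can optimize over it, and over the cut LP, in polynomial time by submodular minimization and the ellipsoid method~\cite{GLS}. For $R\subseteq L$, define
\[
\Phi(R)=\min\{c(z): z\in P,\ z=1\text{ on }\vec R\}-c(R).
\]
The links underlying an integral minimizer form a solution. It costs at most $\Phi(R)$, because each link of $R$ is paid once instead of twice. Moreover, $\Phi(\emptyset)$ is at most twice the value of the cut LP. Thus it suffices to find a set $R$ for which $\Phi(R)$ is noticeably below $2\,\opt$.

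We say that $X$ \emph{splits} $Z$ if both $X\cap Z$ and $Z\setminus X$ are nonempty. In this case, for $Z\ne V$, let
\[
q(X,Z)=\tfrac12\bigl(p(X\cap Z)+p(Z\setminus X)-p(Z)\bigr).
\]
If a solution has exactly $p(Z)$ links leaving $Z$, then at least $q(X,Z)$ of its links lie inside $Z$ and cross $X$. The following lemma is our main use of symmetry.

\begin{lemma}\label{lem:half}
\begin{enumerate}
\item If $X$ splits $Z'$ and $Z'\subseteq Z\subsetneq V$, then $q(X,Z)\le q(X,Z')$.
\item If $X$ splits two disjoint sets $Z$ and $Z'$, then $p(X)\le q(X,Z)+q(X,Z')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $A=X\cap Z$, $B=Z\setminus X$, $A'=X\cap Z'$ and $B'=Z'\setminus X$. For (i), add the inequalities $p(A)+p(Z')\le p(A')+p(A\cup B')$ and $p(B)+p(A\cup B')\le p(B')+p(Z)$. For (ii), apply supermodularity to $X$ and $Z$, and to $X$ and $V\setminus Z$. By symmetry, the average of the two inequalities reads $p(X)\le q(X,Z)+q(X,V\setminus Z)$. Now apply (i) to $Z'\subseteq V\setminus Z$.
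\end{proof}

\subsection{Our results}

\begin{theorem}\label{thm:main}
For all $d,M\ge1$ there is a constant $\delta>0$ such that $(d,M)$-bounded SAP has a deterministic polynomial-time $(2-\delta)$-approximation algorithm.
\end{theorem}

\begin{corollary}\label{cor:main}
Fix $d$ and $M$. The following problems have a $(2-\delta)$-approximation for link costs in $\{0\}\cup[1,M]$, where $k$ is part of the input.
\begin{enumerate}
\item Make a $(k-d)$-edge-connected hypergraph or graph $k$-edge-connected.
\item Make a $(k-d)$-element-connected terminal set of a graph $k$-element-connected, using links between terminals. The same holds with edge-connectivity in place of element-connectivity.
\end{enumerate}
\end{corollary}
\begin{proof}
Buy the links of cost $0$ and take $p=k-g$. In (i), $g$ is the cut function. In (ii), $V$ is the terminal set and $g(X)$ is the least number of edges and non-terminal vertices (or of edges only) whose removal separates $X$ from $V\setminus X$. Each of these functions is symmetric, submodular and computable in polynomial time.
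\end{proof}

There is no bound on the size of the hyperedges. Taking $k=d$ in (i) covers the $k$-edge-connected spanning subgraph problem for every fixed $k$, with free edges allowed.

Our result has clear limits. It does not handle arbitrary costs or unbounded $d$. The constant $\delta$ that comes out of the proof is doubly exponentially small in $d$, and the degree of the running time depends on $d$ and $M$. For the special cases listed above, the known factors are much better than ours.

\subsection{Brief overview of main components}

If the directed solution costs almost $2\,\opt$, then $O$ is an almost optimal directed solution. We use this either to save cost directly or to divide the instance into parts of bounded cost.

\begin{definition}\label{def:dec}
A \emph{part} is a cut $C$ with $p(C)\ge1$, together with a set $A_C$ of arcs with heads in $C$ and a family $\cL_C\ni C$ of nonempty subsets of $C$. A \emph{configuration} of $C$ is a set $B\subseteq A_C$ with $|B\cap\delta^-(X)|\ge p(X)$ for all nonempty $X\subseteq C$, and with equality for $X\in\cL_C$. An arc set is \emph{regular} at $C$ if its arcs with heads in $C$ form a configuration.

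A \emph{$(K,\xi)$-decomposition} consists of a family $\cP$ of disjoint parts and an arc set $D$ with $\chi^D\in P$ such that the following hold.
\begin{enumerate}
\item Every configuration costs at most $K$. Any choice of one configuration per part costs at most $(2+\xi)\opt$ in total.
\item $D$ is regular at every part, and at most $\xi\,\opt$ arcs of $D$ have their head outside the parts.
\item $O$ is regular at $\opt/K$ or more parts, which we call \emph{good}. At most $\xi\,\opt$ arcs of $O$ have their head outside the good parts.
\end{enumerate}
\end{definition}

The algorithm does not know which parts are good. Our main step is to find many links between parts that are used by configurations at both ends.

\begin{theorem}\label{thm:matching}
For all $d,M,K\ge 1$ there are $\xi,\beta>0$ with the following property. Given a $(d,M)$-bounded instance and a $(K,\xi)$-decomposition, one can find in polynomial time a set $W\subseteq L$ with $\Phi(W)\le(2-\beta/2)\opt$.
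\end{theorem}

\begin{theorem}\label{thm:reduction}
For all $d,M\ge 1$ and $\xi>0$ there is $\delta'>0$ with the following property. Suppose that a $(d,M)$-bounded instance is given with an optimal cut LP solution $x\le 3/4$. Then one can compute in polynomial time a list that contains a set $R$ with $\Phi(R)\le(2-\delta')\opt$ or a $(200d^2M,\xi)$-decomposition.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Solve the cut LP. As long as its solution has a link of value more than $3/4$, buy this link, subtract its cut function from $p$, and solve again. Let $R_0$ be the set of links bought. The remaining instance is $(d,M)$-bounded, has optimum at most $\opt$, and has LP value at most $\opt-\frac34c(R_0)$. Completing $R_0$ by the directed solution thus costs at most $2\,\opt-\frac12c(R_0)$ in total.

Theorems~\ref{thm:matching} and~\ref{thm:reduction}, applied to every item of the list, give a second solution. It costs at most $c(R_0)+(2-\delta'')\opt$, where $\delta''=\min\{\delta',\beta/2\}$. Averaging the two bounds with weights $2/3$ and $1/3$ shows that the better solution costs at most $(2-\delta''/3)\opt$.
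\end{proof}

Several ingredients come from earlier work. Splitting an instance into bounded pieces goes back to~\cite{Adj} and was developed for CAP in~\cite{CTZ21}. Bounding a directed completion through laminar families is the technique of~\cite{CTZ22}. For graphs, Lemma~\ref{lem:half} expresses the fact that a tight set is internally about $k/2$-edge-connected, which is also used in~\cite{HKZ}. Lemma~\ref{lem:matroid}, and the idea of measuring a cut by matroid ranks, appear for $k$-arborescences in~\cite{BK}. Claim~\ref{cl:list} is a representative-set argument in the spirit of~\cite{Marx}. What we add is the selection, pruning and completion of the matching (Lemmas~\ref{lem:complete}--\ref{lem:prune}) and the gluing step (Lemma~\ref{lem:glue}).

\subsection{Organization of paper}

Section~\ref{sec:matching} presents the matching-based approach and proves Theorem~\ref{thm:matching}. Section~\ref{sec:reduction} reduces to instances with bounded parts and proves Theorem~\ref{thm:reduction}.

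\section{Our matching-based approach}\label{sec:matching}

Fix a $(K,\xi)$-decomposition. Constants in this section depend only on $d$, $M$ and $K$, and $\xi$ is small in terms of them. A configuration has at most $K$ arcs, so all configurations can be enumerated. Every part is entered by an arc of $O$, so $|\cP|\le 2\,\opt$.

\begin{lemma}\label{lem:matroid}
For each part $C$, the sets $B\cap\delta^-(C)$, where $B$ is a configuration, are the bases of a matroid $\cM_C$ on $\delta^-(C)$ of rank $p(C)$.
\end{lemma}
\begin{proof}
Let $Q\subseteq[0,1]^{A_C}$ be the polytope given by the constraints that define configurations. By standard uncrossing, the tight cut constraints at any $z\in Q$ are spanned, on the support of $z$, by a laminar family $\cT\ni C$.

Form an auxiliary digraph on $\cT\cup\{V\}$. An arc $(u,v)$ becomes an edge from the smallest member containing $u$ and $v$ to the smallest member containing $v$. The equations $w(\delta^-(X))=0$ for $X\in\cT$ say exactly that $w$ is a circulation in this digraph. Hence $Q$ is integral, and the direction of each edge of $Q$ is the signed incidence vector of a cycle.

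The arcs entering $C$ are precisely the auxiliary edges at the node $V$. A cycle contains none of them, or two with opposite signs. So the projection of $Q$ to $\delta^-(C)$ is a $0/1$-polytope whose edges are parallel to vectors $\chi^a-\chi^b$. Such a polytope is the base polytope of a matroid~\cite{GGMS}.
\end{proof}

A link is \emph{usable} if it joins two different parts and neither of its arcs is a loop in the matroid of the part that it enters. A \emph{matching} is a set of usable links no two of which meet the same part. A matching has at most $\opt$ links.

A \emph{state} is a triple $(\cQ,W,E)$. Here $\cQ\subseteq\cP$ is a family of \emph{closed} parts, and $W$ is a matching between closed parts, whose arcs we call \emph{forced}. The set $E\subseteq \vec L\setminus\vec W$ consists of \emph{extra} arcs. The \emph{nodes} of the state are the closed parts and the remaining single vertices. A \emph{$\cQ$-cut} is a cut that splits no closed part. The \emph{supply} of a node $N$ to a set $Y\subseteq\delta^-(N)$ is
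\[
s_N(Y)=\max_B |(B\cup E)\cap Y|.
\]
If $N$ is a closed part, $B$ ranges over the bases of $\cM_N$ that contain the forced arc entering $N$, if there is one. Otherwise, $B=\emptyset$. The \emph{surplus} of a $\cQ$-cut $X$ is
\[
\sigma(X)=\sum_{N\subseteq X}s_N\bigl(\delta^-(X)\cap\delta^-(N)\bigr)-p(X).
\]
The state is \emph{feasible} if $\sigma\ge0$. Each $s_N$ is a matroid rank function. Therefore $\sigma$ is submodular on intersecting pairs of $\cQ$-cuts, and $\sigma\ge-d$. By the greedy algorithm, for any chain of sets $Y$ there is one basis attaining all the values $s_N(Y)$. Removing links from $W$ or adding arcs to $E$ never decreases $\sigma$.

Feasibility alone does not yield a cheap solution. An extra arc entering a closed part may fail to enter a cut that splits this part. We therefore ask for a second feasible state, in which such parts are no longer closed.

\begin{definition}
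Let $\cZ_1$ be the family of parts containing a head of an arc in $E_1$. The triple $(W,E_1,E_2)$ is \emph{certified} if $(\cP,W,E_1)$ and $(\cP\setminus\cZ_1,W,E_2)$ are feasible states and $W$ meets no part containing a head of an arc in $E_1\cup E_2$.
\end{definition}

\begin{lemma}\label{lem:complete}
Let $K'=M+(d+2)K$. Every certified triple satisfies
\[
\Phi(W)\le(2+\xi)\opt-|W|+K'(|E_1|+|E_2|).
\]
\end{lemma}

We look for two kinds of links. Let $E_0$ be the set of arcs of $D$ with heads outside the parts. The state $(\cP,\emptyset,E_0)$ is feasible, because $D$ is regular at every part. A usable link $\ell$ is \emph{safe} if $(\cP,\{\ell\},E_0)$ is feasible. This can be tested in polynomial time.

A usable link $\ell$ between good parts $C$ and $C'$ is \emph{compatible} if $\OPT$ has a link $\ell^*$ between $C$ and $C'$ with the following property: replacing the arcs of $\ell^*$ by those of $\ell$ turns $O\cap\delta^-(C)$ and $O\cap\delta^-(C')$ into bases again. The algorithm cannot test this.

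\begin{lemma}\label{lem:candidates}
There is a constant $\beta_0\in(0,1)$ for which one can compute a constant number of matchings such that one of them consists of at least $\beta_0\opt$ safe links, or one of them contains at least $\beta_0\opt$ compatible links.
\end{lemma}

\begin{lemma}\label{lem:prune}
There is a constant $\beta>0$ with the following property. From a matching of either kind in Lemma~\ref{lem:candidates}, one can compute a constant number of triples, one of which is certified and satisfies $|W|\ge\beta\,\opt$ and $K'(|E_1|+|E_2|)\le\beta\,\opt/4$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:matching}]
Apply Lemma~\ref{lem:prune} to every matching from Lemma~\ref{lem:candidates}, and return the set $W$ with the smallest $\Phi(W)$. By Lemma~\ref{lem:complete}, $\Phi(W)\le(2+\xi-\frac34\beta)\opt$. Take $\xi\le\beta/4$.
\end{proof}

\subsection{Existence of good matchings (proof of Lemma~\ref{lem:candidates})}

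Let $H$ be the simple graph on $\cP$ in which two parts are adjacent if a usable link joins them. We show that links that are not safe can rarely have an end of high degree in $H$, if $\OPT$ uses them.

For a matching $U$, write $\sigma_U$ for the surplus in $(\cP,U,E_0)$, and put $\sigma_\ell=\sigma_{\{\ell\}}$. The \emph{loss} of $\ell$ is the function $\sigma_\emptyset-\sigma_\ell$, which takes values in $\{0,1,2\}$. Losses of the links of a matching add up.

A part $C\subseteq X$ lies on the \emph{border} of a $\cP$-cut $X$ if some non-loop of $\cM_C$ enters $X$. A part in $X$ that is not on the border has all its $H$-neighbors in $X$. The loss of $\ell$ on $X$ is zero unless both parts of $\ell$ lie in $X$ and one of them is on the border.

If $\ell$ is usable but not safe, then all minimizers of $\sigma_\ell$ contain both parts of $\ell$. So there is a unique minimal minimizer $X_\ell$. Since $\sigma_\emptyset(X_\ell)\le1$ and $p\le d$, the border of $X_\ell$ has at most $d+1$ parts.

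\begin{claim}\label{cl:count}
Let $\Delta>2d+2$. Let $U$ be a matching of links that are not safe, each of which meets a part of $H$-degree at least $\Delta$. If a vertex set $T$ intersects $X_\ell$ for every $\ell\in U$, then
\[
|U|\le(2d+3)\Bigl(d|T|+\frac{6d\,\opt}{\Delta-2d-2}\Bigr).
\]
\end{claim}
\begin{proof}
Draw an arrow from $m$ to $\ell\neq m$ if a part of $\ell$ is on the border of $X_m$. Out-degrees are at most $d+1$. After losing a factor $2d+3$, we may thus assume that there are no arrows in $U$. For distinct $\ell,m\in U$ there are then two possibilities. Either both parts of $\ell$ lie in $X_m$ and off its border, which we write as $\ell\prec m$, or neither part of $\ell$ lies in $X_m$. The relation $\prec$ need not be antisymmetric.

We need three facts. In each proof, $\sigma$ is the surplus with exactly the links under consideration forced.
\begin{enumerate}[label=(\alph*)]
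\item \emph{If no two of $\ell_1,\dots,\ell_t$ are related by $\prec$ and the sets $X_i=X_{\ell_i}$ share a vertex, then $t\le d$.}
The set $X_i\cap(X_1\cup\dots\cup X_{i-1})$ contains no part of a forced link, so its surplus is nonnegative. As $\sigma(X_i)\le-1$, submodularity gives $-d\le\sigma(X_1\cup\dots\cup X_t)\le-t$.
\item \emph{If $\ell_i\prec\ell_j$ for all $i\neq j$, then $t\le d$.}
No part of a forced link is on the border of $X_i\cup(X_1\cap\dots\cap X_{i-1})$, so the surplus of this set is nonnegative. Hence $-d\le\sigma(X_1\cap\dots\cap X_t)\le-t$.
\item \emph{If $\ell\prec m$ and $m\not\prec\ell$, then $X_\ell\subseteq X_m$.}
The link $\ell$ has no loss on supersets of $X_m$, and $m$ has no loss on subsets of $X_\ell$. So submodularity gives
\[
\sigma_\ell(X_\ell\cap X_m)+\sigma_m(X_\ell\cup X_m)\le\sigma_\ell(X_\ell)+\sigma_m(X_m).
\]
Thus $X_\ell\cap X_m$ minimizes $\sigma_\ell$ and equals $X_\ell$.
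\end{enumerate}

Order $T$ linearly, and let the \emph{index} of $\ell$ be the first vertex of $T$ in $X_\ell$. By (a), all but at most $d|T|$ links $\ell\in U$ have a link $\ell^+\in U$ of the same index with $\ell\prec\ell^+$. Consider such a link, and let $C_\ell$ be a part of $\ell$ with at least $\Delta$ neighbors. All these neighbors lie in $X_{\ell^+}$. At least $\Delta-2d-2$ of them are on the border of neither $X_\ell$ nor $X_{\ell^+}$, and we charge $\ell$ to each of those. Since $|\cP|\le2\,\opt$, it remains to show that each part $C$ is charged at most $3d$ times.

First consider the links $\ell$ charged to $C$ with $C\subseteq X_\ell$. For any two of them, $\ell$ and $m$, the neighbor $C_m$ of $C$ lies in $X_\ell$, so $m\prec\ell$. By (b), there are at most $d$ such links.

Now let $\ell_1,\dots,\ell_t$ be the links charged to $C$ with $C\not\subseteq X_{\ell_i}$, where $\ell_t$ has the largest index. No two of them are related, since $\ell_i\prec\ell_j$ would put $C$ into $X_{\ell_j}$. Let $m=\ell_t^+$. The part $C$ lies in $X_m$ and off its border, so $\ell_i\neq m$ and $\ell_i\prec m$ for all $i$. By (a), $m\prec\ell_i$ holds for at most $d$ values of $i$. For all other $i$, fact (c) gives $X_{\ell_i}\subseteq X_m$. The index of $\ell_i$ is then at least that of $m$, and hence equal to that of $\ell_t$. By (a), this too happens for at most $d$ values of $i$. So $t\le2d$.
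\end{proof}

The next claim takes care of parallel links.

\begin{claim}\label{cl:list}
For each edge $CC'$ of $H$, one can compute a list of at most $d^{d+1}$ usable links between $C$ and $C'$. If both parts are good and joined by a link of $\OPT$, then the list contains a compatible link.
\end{claim}
\begin{proof}
View both matroids as matroids on the usable links between $C$ and $C'$. Start with $I=\emptyset$. Given $I$, consider the links not spanned by $I$ in $\cM_{C'}$, and choose a maximal subset of them that is independent in $\cM_C$. Add each chosen link $\ell$ to the list and recurse on $I\cup\{\ell\}$. Both the branching and the depth are at most $d$.

Let $\ell^*\in\OPT$ join $C$ and $C'$. Let $F$ and $F'$ be the flats spanned by the other arcs of $O$ that enter $C$ and $C'$, respectively. We need a listed link outside both flats. As long as $I\subseteq F'$, the link $\ell^*$ is among those considered, so some chosen link $\ell$ lies outside $F$. If $\ell\notin F'$, we are done. Otherwise continue with $I\cup\{\ell\}\subseteq F'$. This cannot go on forever.
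\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:candidates}]
Let $\alpha=1/(8dK)$. Each good part is left by at least one and at most $d$ links of $\OPT$. At most $\xi\,\opt$ of these links end outside the good parts. Hence, for $\xi\le1/(2K)$, the solution $\OPT$ contains a matching $W^*$ of at least $\alpha\,\opt$ links between good parts.

The first matching that we output is a maximal matching of safe links. Suppose that it has fewer than $\alpha\,\opt/8$ links. Then at most $\alpha\,\opt/4$ links of $W^*$ are safe.

Let $T$ be the set of heads of arcs of $O$ outside the good parts, so $|T|\le\xi\,\opt$. If $\ell\in W^*$ is not safe, then $T$ intersects $X_\ell$. Otherwise, the bases given by $O$ would show that $\sigma_\ell(X_\ell)\ge0$. By Claim~\ref{cl:count}, there is a constant $\Delta$ such that, for small $\xi$, at most $\alpha\,\opt/4$ of these links meet a part of degree at least $\Delta$. So at least $\alpha\,\opt/2$ links of $W^*$ join parts of degree less than $\Delta$.

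Color the edges of $H$ between such parts properly with $2\Delta$ colors. Pad all lists of Claim~\ref{cl:list} to length $d^{d+1}$ by repetition. For each color and each position $j$, output the matching formed by the $j$-th listed links of the edges of that color. One of these matchings has at least $\beta_0\opt$ compatible links, where $\beta_0=\alpha/(4\Delta d^{d+1})\le\alpha/8$.
\end{proof}

\subsection{Pruning a matching (proof of Lemma~\ref{lem:prune})}

We repair an infeasible state by raising its minimum surplus one unit at a time. There are two kinds of \emph{operations}. We may \emph{release} a forced arc, so that the bases of the part it enters need no longer contain it. We may also \emph{add} to $E$ an arc that is not forced. Operation $j$ increases $\sigma$ by a function $h_j$ with values in $\{0,1\}$, and it \emph{hits} $X$ if $h_j(X)=1$.

Suppose that the operation concerns an arc $a$ entering a node $N$. It hits only cuts $X\supseteq N$. Put $Y=(\delta^-(X)\cap\delta^-(N))\setminus E$.
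\begin{itemize}
\item Releasing $a$ hits $X$ exactly if the tail of $a$ is in $X$ and $Y$ spans $a$ in $\cM_N$.
\item Adding $a$ hits $X$ exactly if $a\in Y$ and $Y\setminus\{a\}$ spans $a$ in the matroid defining $s_N$.
\end{itemize}
The set $Y$ shrinks as $X$ grows. So, in any laminar family, the cuts hit by one operation form a vertical path in the inclusion forest. For the two arcs of one link, both paths start at the smallest cut containing both of its parts, unless they are empty. Thus one of the two releases hits everything that the other hits. We call it the \emph{dominant} release for this laminar family.

\begin{claim}\label{cl:raise}
Let $\cT$ be the family of minimizers of $\sigma$, and let some permitted operations be given with nonnegative costs. Suppose that for each laminar $\cT'\subseteq\cT$ there are weights $t_j\ge0$ of total cost at most $\theta$ with $\sum_jt_jh_j(X)\ge1$ for all $X\in\cT'$. Then one can find in polynomial time permitted operations of total cost at most $\theta$ whose joint application increases $\min\sigma$.
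\end{claim}
\begin{proof}
Consider the LP with the constraints $\sum_jt_jh_j(X)\ge1$ for all $X\in\cT$ and $t\ge0$. For intersecting $X,X'\in\cT$, both $X\cap X'$ and $X\cup X'$ are in $\cT$. Since $\sigma+h_j$ is submodular, $h_j$ is submodular on such pairs. By uncrossing, the dual has an optimal solution with laminar support. So the LP value is at most $\theta$.

On a laminar family, the constraint matrix is a network matrix. Hence the system is totally dual integral and the LP is integral~\cite{EG}. We can separate by minimizing $\sigma+\mu\sum_jt_jh_j$ for a small $\mu>0$. This function is a convex combination of functions that are submodular on intersecting pairs. Finally, applying several operations helps a cut at least as much as applying any one of them.
\end{proof}

Whenever an arc is released, we remove its link from $W$. Since $\sigma\ge-d$, any state becomes feasible after $d$ rounds of raising. A round on a feasible state does nothing. We now fix the constants
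\[
\beta_{i+1}=\frac{\beta_i^2}{16},\qquad \beta=\beta_{2d},\qquad \lambda_2=\frac{16dK'}{\beta},\qquad \lambda_1=\frac{16dK\lambda_2}{\beta},\qquad \xi\le\frac{\beta}{8\lambda_1}.
\]

\paragraph{A matching of safe links.}
Start with $(\cP,W,E_0)$ and permit only releases, each at cost $1$. Every cut of negative surplus has at least two links of positive loss. Hence weight $1/2$ on all dominant releases satisfies Claim~\ref{cl:raise}, and each round keeps at least half of $W$. We end with a certified triple $(W,E_0,E_0)$. It satisfies $|W|\ge2^{-d}\beta_0\opt\ge\beta\,\opt$ and $2K'|E_0|\le\beta\,\opt/4$.

\paragraph{A matching with many compatible links.}
For a state $(\cQ,W,E)$, let $G\subseteq W$ be the set of compatible links. Let $O_\cQ$ be the set of arcs of $O$ whose heads do not lie in a good part of $\cQ$.

\begin{claim}\label{cl:cert}
Every $\cQ$-cut $X$ with $\sigma(X)<0$ is hit by releasing an arc of a link in $W\setminus G$ or by adding an arc of $O_\cQ$.
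\end{claim}
\begin{proof}
Suppose not. We show that each node $N\subseteq X$ supplies at least as many arcs to $\delta^-(X)$ as $O$ does. This implies $\sigma(X)\ge0$, a contradiction. Let $Y=\delta^-(X)\cap\delta^-(N)$.

Suppose first that $N$ is not a good part of $\cQ$. Each arc of $O\cap Y$ is extra, is forced, or does not hit $X$ when added. In all three cases it is a coloop of $Y$ in the matroid defining $s_N$. So $s_N(Y)\ge|O\cap Y|$.

Now let $N$ be a good part of $\cQ$. If $N$ has no forced arc, use the basis $O\cap\delta^-(N)$. If its forced arc belongs to a link of $W\setminus G$, then releasing it does not change $s_N(Y)$, and the same bound holds. If the link is in $G$, use the exchanged basis from the definition of compatibility. The two exchanged arcs have their tails in the same closed part, so this basis has $|O\cap Y|$ arcs in $Y$.
\end{proof}

\begin{claim}\label{cl:round}
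Suppose that an infeasible state satisfies $|G|\ge b\,\opt$ and $\lambda|O_\cQ|\le b\,\opt/4$, where $0<b\le1$ and $\lambda>0$. Then one can compute $\lfloor4/b\rfloor+1$ states with larger minimum surplus. Each of them has at most $2\,\opt/\lambda$ new extra arcs, and one of them keeps at least $b^2\opt/8$ links of $G$.
\end{claim}
\begin{proof}
Let $U_1=W$. In step $i$, releasing an arc of a link in $U_i$ costs $1$, other releases are free, and adding an arc costs $\lambda$. Apply Claim~\ref{cl:raise} to the given state, using an optimal LP solution. Let $W_i\subseteq U_i$ consist of the links with no released arc. Output the state with the matching $W_i$ and the enlarged set of extra arcs, and put $U_{i+1}=U_i\setminus W_i$.

By Claim~\ref{cl:cert}, the dominant releases of the links in $W\setminus G$ and the additions of arcs of $O_\cQ$ hit every cut of a given laminar family of minimizers. So step $i$ costs at most
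\[
|U_i|-|G\cap U_i|+b\,\opt/4\le2\,\opt.
\]
This bounds the number of new extra arcs. It also gives $|W_i|\ge b\,\opt/4$ whenever $|G\cap U_i|\ge b\,\opt/2$. The sets $W_i$ are disjoint and $|W|\le\opt$, so the latter condition fails in some step. The at most $4/b$ earlier sets $W_i$ then contain at least $b\,\opt/2$ links of $G$. One of them contains at least $b^2\opt/8$.
\end{proof}

We run two phases of $d$ rounds each and branch over all outputs of Claim~\ref{cl:round}. Round $i=0,\dots,2d-1$ uses $b=\beta_i$. We follow a branch that keeps at least $2\beta_{i+1}\opt$ compatible links in round $i$.

The first phase starts from $(\cP,W,\emptyset)$ and uses $\lambda_1$. This is allowed because $|O_\cP|\le\xi\,\opt$. The phase ends with a feasible state whose set $E_1$ of extra arcs satisfies
\[
|\cZ_1|\le|E_1|\le 2d\,\opt/\lambda_1=\beta\,\opt/(8K\lambda_2).
\]
Remove the links that meet $\cZ_1$. At least $\beta_d\opt$ compatible links remain.

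The second phase starts from $(\cP\setminus\cZ_1,W,\emptyset)$ and uses $\lambda_2$. This is allowed because
\[
|O_{\cP\setminus\cZ_1}|\le\xi\,\opt+K|\cZ_1|\le\beta\,\opt/(4\lambda_2).
\]
It ends with a feasible state whose set $E_2$ of extra arcs satisfies $|E_2|\le\beta\,\opt/(8K')$. Remove the links that meet a part containing a head of $E_2$. At least $\beta\,\opt$ links remain. Shrinking $W$ preserves the feasibility of both final states, so $(W,E_1,E_2)$ is certified. Finally, $K'(|E_1|+|E_2|)\le\beta\,\opt/4$. This proves Lemma~\ref{lem:prune}.\qed

\subsection{Completing matchings to solutions (proof of Lemma~\ref{lem:complete})}

Let $\cZ_2$ consist of the parts outside $\cZ_1$ that contain a head of $E_2$, and let $\cZ=\cZ_1\cup\cZ_2$. We refer to the two feasible states as the first and the second. Let $\mathcal A$ be the family of arc sets that contain $\vec W$, are regular at every part outside $\cZ$, and cost at most $(2+\xi)\opt+K'(|E_1|+|E_2|)$.

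\begin{claim}\label{cl:laminar}
For every laminar family $\cS$ of $(\cP\setminus\cZ)$-cuts, some $A\in\mathcal A$ satisfies $|A\cap\delta^-(X)|\ge p(X)$ for all $X\in\cS$.
\end{claim}
\begin{proof}
Start with $A=E_1\cup E_2$. For each part $C$, the members of $\cS$ containing $C$ form a chain. Add a configuration that attains the supply of $C$ to all of them and contains the forced arc, if there is one. For $C\in\cZ_2$, use the supply in the second state, which is at least that in the first. For all other parts, use the first state. For parts outside $\cZ$, the two supplies agree.

For each $C\in\cZ$, we add more arcs. Let $B_C$ be the configuration just chosen.
\begin{itemize}
\item Add the reverse of each arc of $B_C$ that has both ends in $C$.
\item For each of the at most $d$ tails $t$ of arcs in $B_C\cap\delta^-(C)$, add a configuration $B$ that maximizes $|B\cap\delta^-(X\cup C)|$ for all $X\in\cS$ containing $t$. This is possible because these sets $X$ form a chain.
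\end{itemize}
These additions cost at most $(d+1)K$ per part of $\cZ$, and $|\cZ|\le|E_1|+|E_2|$. So $A\in\mathcal A$. Now let $X\in\cS$.

\emph{Case 1: $X$ splits no part of $\cZ_2$.} Then $X$ is a $(\cP\setminus\cZ_1)$-cut, and $A$ provides the supply of all its nodes in the second state. That state is feasible.

\emph{Case 2: $X$ splits at least two parts of $\cZ$.} Let $C$ be one of them, and let $j$ be the number of arcs of $B_C\cap\delta^-(C)$ with heads in $X$. Inside $C$, at least $p(X\cap C)-j$ arcs of $B_C$ enter $X$, and at least $p(C\setminus X)-(p(C)-j)$ arcs leave it. The larger of these two numbers is at least $q(X,C)$. Since we added the reverse arcs, at least $q(X,C)$ arcs of $A$ inside $C$ enter $X$. Apply this to two parts and use Lemma~\ref{lem:half}(ii).

\emph{Case 3: $X$ splits exactly one part $C$ of $\cZ$, and $C\in\cZ_2$.} Then $X'=X\cup C$ is a $\cP$-cut. At each node of $X'$ other than $C$, the number of arcs of $A$ entering $X$ is at least the supply of that node to $X'$ in the first state.

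In the first state, $C$ has neither a forced nor an extra arc. Some configuration $B\subseteq A$ of $C$ attains its supply to $X'$. Indeed, if $X$ contains one of the tails $t$, we added such a configuration, and otherwise $B_C$ works. At least $p(X\cap C)$ arcs of $B$ enter $X\cap C$. Of these, at most $p(C)-|B\cap\delta^-(X')|$ have their tail in $X$. Feasibility of the first state now gives
\[
|A\cap\delta^-(X)|\ \ge\ p(X')+p(X\cap C)-p(C)\ \ge\ p(X).\qedhere
\]
\end{proof}

We claim that some convex combination $z$ of the sets in $\mathcal A$ satisfies the constraints of all $(\cP\setminus\cZ)$-cuts. Otherwise, the minimax theorem gives a probability vector $\mu$ on these cuts and some $\omega>0$ with
\[
\sum_X\mu_X\bigl(p(X)-|A\cap\delta^-(X)|\bigr)\ge\omega\qquad\text{for all }A\in\mathcal A .
\]
Uncrossing two intersecting cuts preserves these inequalities. So a choice of $\mu$ maximizing $\sum_X\mu_X|X|^2$ has laminar support, which contradicts Claim~\ref{cl:laminar}.

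The function $z(\delta^-(X))-p(X)$ is submodular on intersecting cuts. For a part $C\notin\cZ$, it vanishes on $C$ and is nonnegative on subsets of $C$. Hence it does not increase when a cut $X$ that splits $C$ is replaced by $X\cup C$. It follows that $z\in P$. Since $z=1$ on $\vec W$, we get $\Phi(W)\le c(z)-c(W)\le c(z)-|W|$, and Lemma~\ref{lem:complete} follows.\qed

\section{Reducing to instances with bounded parts}\label{sec:reduction}

We now prove Theorem~\ref{thm:reduction}. We may assume $\opt>0$. Put
\[
\tau=\min\{\xi/7,\,1/20\},\qquad \Lambda=\lceil80dM/\tau\rceil .
\]
Next choose $\gamma>0$ sufficiently small, then $\varepsilon>0$ sufficiently small in terms of $\gamma$, and let $\eta=\sqrt\varepsilon$. Let $D$ be a cheapest arc set with $\chi^D\in P$. Let $\vec x$ assign the value $x_\ell$ to both arcs of $\ell$. Each of $O$, $D$ and $\vec x$ costs at most $2\,\opt$.

\subsection{A laminar family that is almost tight}

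We use laminar families in which a cut may occur several times. Copies of a cut are regarded as a chain in the inclusion forest. Given such a family $\cL$, let $n(a)$ be the number of members entered by the arc $a$. Call $a$ \emph{tight} if $c_a\le\tau(n(a)+2)$. For $z\in P$, the \emph{excess} at $S\in\cL$ is $z(\delta^-(S))-p(S)$. The \emph{defect} of $z$ is its total value on arcs that are not tight plus its total excess.

\begin{lemma}\label{lem:family}
Suppose that $\Phi(\emptyset)>(2-\frac{\varepsilon}{4d})\opt$. Then one can compute polynomially many laminar families, one of which, $\cL$, has the following properties.
\begin{enumerate}
\item $p(S)\ge1$ for all $S\in\cL$, and $\tau\, n(a)\le(1+\tau)c_a$ for all arcs $a$.
\item Each of $O$, $D$ and $\vec x$ has defect at most $4\varepsilon\,\opt/\tau$.
\item $\opt/(\tau d)\le|\cL|\le3\,\opt/\tau$.
\end{enumerate}
\end{lemma}
\begin{proof}
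Drop the upper bounds from $P$, and let $z'$ be an optimal solution of the resulting LP, of value $h$. Its entries are at most $d$. Since $x\le3/4$, the point $\frac1{4d}z'+(1-\frac1{4d})\vec x$ lies in $P$. The assumption therefore implies $h>(2-\varepsilon)\opt$.

Compute an optimal dual solution $y$ with laminar support~\cite{GLS,HLST}. We may assume that $p\ge1$ on the support. Let $y(a)\le c_a$ be the total weight of the cuts entered by $a$. For each $z\in\{O,D,\vec x\}$,
\begin{equation}\label{eq:slack}
\sum_a\bigl(c_a-y(a)\bigr)z_a+\sum_Sy_S\bigl(z(\delta^-(S))-p(S)\bigr)=c(z)-h\le\varepsilon\,\opt .
\end{equation}
Give each set $S$ of the support the half-open interval of length $y_S$ that starts at $\sum_{S'\supsetneq S}y_{S'}$. For a uniformly random shift $s\in[0,\tau)$, put one copy of $S$ into $\cL$ for each point of $s+\tau\mathbb Z$ in this interval. There are only polynomially many outcomes.

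The intervals of the sets entered by an arc $a$ form a single interval of length $y(a)$. So $|\tau\,n(a)-y(a)|\le\tau$, which gives (i). An arc that is not tight has $c_a-y(a)>\tau$. By~\eqref{eq:slack}, such arcs contribute at most $\varepsilon\,\opt/\tau$ to each defect. The expected number of copies of $S$ is $y_S/\tau$. So for some shift, the three total excesses sum to at most $3\varepsilon\,\opt/\tau$. This proves (ii).

For (iii), note that $\sum_{a\in O}n(a)$ equals $\sum_{S\in\cL}p(S)$ plus the total excess of $O$. This sum is at most $2(1+\tau)\opt/\tau$ by (i). Conversely, every tight arc satisfies
\begin{equation}\label{eq:tight}
\tau\,n(a)\ge(1-2\tau)c_a .
\end{equation}
Together with (ii) and $p\le d$, this gives the lower bound for small $\varepsilon$.
\end{proof}

We put $R=\emptyset$ on the output list and carry out the constructions below for every family from Lemma~\ref{lem:family}. For the analysis, let $\cL$ be the right one. Call a member \emph{large} if its subtree has more than $\Lambda$ members, and \emph{small} otherwise. By (i), a cut has fewer than $\Lambda$ copies.

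\subsection{Gluing solutions along tight cuts}

Let $\cB$ be a laminar family of distinct cuts. Call each $S\in\cB$ and its complement a \emph{side}. Each $S\in\cB\cup\{V\}$ defines a \emph{cell}. The \emph{pockets} of this cell are the children of $S$ and, if $S\neq V$, the set $V\setminus S$. A nonempty proper subset of $V$ is \emph{local} to a cell if it splits none of its pockets.

\begin{lemma}\label{lem:glue}
Suppose that each cell has a vector $u\in[0,1]^L$ with $u(\delta(X))\ge p(X)$ for its local sets $X$ and $u(\delta(Z))\le p(Z)+\eta$ for its pockets $Z$. Then the coordinatewise maximum $\bar u$ of these vectors satisfies $\bar u(\delta(X))\ge p(X)-\eta$ for all $X$.
\end{lemma}
\begin{proof}
Suppose that $X$ splits a side $Z$, and let $Z'\subseteq Z$ be a minimal side split by $X$. Consider the cell that has $V\setminus Z'$ as a pocket, and let $u$ be its vector. Its other pockets are proper subsets of $Z'$. So $X\cap Z'$ and $Z'\setminus X$ are local to it. The links inside $Z'$ that cross $X$ have total $u$-value
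\[
\tfrac12\bigl(u(\delta(X\cap Z'))+u(\delta(Z'\setminus X))-u(\delta(Z'))\bigr)\ \ge\ q(X,Z')-\tfrac\eta2\ \ge\ q(X,Z)-\tfrac\eta2,
\]
by Lemma~\ref{lem:half}(i). If $X$ splits both sides of some $S\in\cB$, Lemma~\ref{lem:half}(ii) now gives the claim.

Otherwise, direct each edge of the tree of cells away from a side that $X$ does not split. Then $X$ is local to the cell at any sink.
\end{proof}

\subsection{Many large members}

Suppose that at least $\gamma|\cL|$ members are large. A \emph{region} is a pair $(S,S')$, where $S$ is a member and $S'$ is a descendant of $S$ or the empty set. It \emph{owns} the members that are in the subtree of $S$ but not in that of $S'$. Its \emph{inner} links are those with both ends in $S\setminus S'$.

We first find at least $\gamma|\cL|/(8\Lambda)$ regions that each own at least $\Lambda$ members. If there are that many minimal large members $S$, take the pairs $(S,\emptyset)$. Otherwise, the forest of large members decomposes into fewer than $\gamma|\cL|/(4\Lambda)$ unbranched vertical paths. Cut these into segments of $\Lambda+1$ members, discarding the remainders, and let each segment define a region by its two ends. In both cases, the regions own disjoint families of members. The sets $S\setminus S'$ are nonempty and pairwise disjoint.

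A \emph{patch} for $(S,S')$ is a link set $J$ that covers $p$ on all sets splitting neither $V\setminus S$ nor $S'$. It must also have exactly $p(S)$ links leaving $S$ and, if $S'\ne\emptyset$, exactly $p(S')$ links leaving $S'$. Let $x_{\rm in}$ be the restriction of $x$ to the inner links. We \emph{select} a region if $\vec x$ has excess at most $\eta$ at $S$ and $S'$, and there is a patch $J$ with
\[
|J|\le 32\tau d\Lambda/\gamma+2dM\qquad\text{and}\qquad c(J)\le2c(x_{\rm in})-1 .
\]
Such a patch can be found by enumeration and submodular minimization.

\begin{claim}\label{cl:select}
At least $\gamma|\cL|/(16\Lambda)$ regions are selected.
\end{claim}
\begin{proof}
At most $\gamma|\cL|/(32\Lambda)$ regions own more than $32\Lambda/\gamma$ members. Discard them. Also discard a region in any of the following cases:
\begin{itemize}
\item $\vec x$ has excess more than $\eta$ at $S$ or $S'$;
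\item $O$ has positive excess at $S'$ or at an owned member;
\item some arc of an inner link of $\OPT$ is not tight.
\end{itemize}
By Lemma~\ref{lem:family}(ii), these cases affect at most $16\eta\,\opt/\tau$ regions. For small $\varepsilon$, enough regions remain. We show that each of them is selected.

Let $\pi$ be $\tau$ times the sum of $p$ over the owned members, so $\pi\ge80dM$. The links of $\OPT$ that are inner or cross $S$ or $S'$ form a patch $J$. Arcs of inner links enter only owned members. By~\eqref{eq:tight},
\[
c(J)\le\frac{\pi}{2(1-2\tau)}+2dM\le\tfrac59\pi+2dM .
\]
In particular, $|J|$ obeys the required bound.

Conversely, any link with an arc entering an owned member is inner or crosses $S$ or $S'$. The links crossing $S$ or $S'$ have total $x$-value at most $4d$. So Lemma~\ref{lem:family}(i) gives $\pi\le(1+\tau)(2c(x_{\rm in})+8dM)$. Hence
\[
2c(x_{\rm in})-c(J)\ge(\tfrac{20}{21}-\tfrac59)\pi-10dM\ge1 .\qedhere
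\]
\end{proof}

Let $R$ be the union of the patches of the selected regions. Obtain $x'$ from $x$ by setting all inner links of these regions to zero. Apply Lemma~\ref{lem:glue} to the family of their sets $S$ and nonempty sets $S'$. Each selected region is a cell, for which we use its patch. For every other cell we use $x'$. This is valid because each zeroed link lies inside a pocket of such a cell.

Thus $\max\{\chi^R,x'\}$ covers $p-\eta$. The demands left by $R$ are integers, so $x'/(1-\eta)$ covers them on $L\setminus R$. Its entries are at most $1$, since $x\le3/4$. We have $|\cL|/\Lambda\ge\opt/(81d^2M)$, and therefore Claim~\ref{cl:select} gives
\[
\Phi(R)\ \le\ c(R)+\frac{2c(x')}{1-\eta}\ \le\ \frac{2\,\opt}{1-\eta}-\frac{\gamma\,\opt}{1296\,d^2M}.
\]
For small $\varepsilon$, this is at most $(2-\delta')\opt$ for a constant $\delta'>0$. We also take $\delta'\le\varepsilon/(4d)$, which accounts for the case excluded in Lemma~\ref{lem:family}.

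\subsection{Few large members}

Now suppose that fewer than $\gamma|\cL|$ members are large. The \emph{candidates} are the maximal small members. They are disjoint, and there are at least $(1-\gamma)|\cL|/\Lambda\ge\opt/(100d^2M)$ of them.

Let $n'(a)$ be the number of small members entered by $a$, and call $a$ \emph{admissible} if $c_a\le\tau(n'(a)+2)$. For a candidate $C$, let $A_C$ be the set of admissible arcs with heads in $C$, and let $\cL_C$ be the family of small members contained in $C$. Let $\cP$ consist of the candidates at which $D$ is regular. We check that $(\cP,D)$ satisfies Definition~\ref{def:dec} with $K=200d^2M$.

As in~\eqref{eq:tight}, every configuration $B$ of $C$ satisfies
\[
(1-2\tau)\,c(B)\le\tau\sum_{a\in B}n'(a)=\tau\sum_{S\in\cL_C}p(S)\le\tau d\Lambda\le81d^2M,
\]
where members are counted with multiplicity. So $c(B)\le K$. Summing over the parts and using Lemma~\ref{lem:family}(i), one configuration per part costs at most
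\[
\frac{\tau}{1-2\tau}\sum_{a\in O}n(a)\le\frac{2(1+\tau)}{1-2\tau}\,\opt\le(2+\xi)\opt .
\]
This is property (i).

Put $\nu=(4\varepsilon+3d\gamma)\opt/\tau$. An arc that is not admissible is not tight or enters a large member. So each of $O$ and $D$ has at most $\nu$ such arcs, and each has total excess at most $\nu$. Consequently, all but at most $4\nu$ candidates are good parts.

An admissible arc enters a small member, so its head lies in a candidate. The number of admissible arcs of $O$ or of $D$ with heads in a given candidate is at most $d\Lambda$ plus the excess at its members. Hence each of $O$ and $D$ has at most $6d\Lambda\nu$ arcs with heads outside the good parts. For small $\gamma$ and $\varepsilon$, this is at most $\xi\,\opt$, and at least $\opt/K$ parts are good. So properties (ii) and (iii) hold as well, which completes the proof of Theorem~\ref{thm:reduction}.\qed

\end{document}
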